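# Exact thresholds for the twisted $L^2$-torsion of mapping tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hughes and Lück proved that the twisted $L^2$-torsion function of a finite complex fibring over the circle with fibre $F$ equals $0$ for $t<T_0$ and $\chi(F)\log t$ for $t>T_\infty$. They assume that the fundamental group is residually finite and satisfies the Farrell–Jones Conjecture. We remove the second hypothesis, weaken the first to soficity, and give a formula valid for all $t$. Our main result determines the optimal thresholds when $F$ is a compact oriented surface with $\chi(F)<0$. They are $T_0=\lambda^{-1/2}$ and $T_\infty=\lambda^{1/2}$, where $\lambda$ is the stretch factor of the monodromy. In particular, the $L^2$-Alexander torsion determines the entropy of the monodromy.

## 1. Introduction

Let $f\colon F\to F$ be a cellular homotopy equivalence of a connected finite CW-complex. Let $Y$ be a finite CW-complex homotopy equivalent to the mapping torus $T_f$. Put $G=\pi_1(Y)$, and let $\phi\colon G\to\mathbb Z$ be the fibration class.

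For $t>0$, write $x\mapsto x_t$ for the ring homomorphism $\mathbb ZG\to\mathbb CG$ given by $g\mapsto t^{\phi(g)}g$. The *twisted $L^2$-torsion function* $\rho(t)$ is the $L^2$-torsion of the twisted cellular chain complex $C_*(\widetilde Y)_t$. It is defined up to adding integer multiples of $\log t$. We use the sign convention for torsion of [HL, L], so for 3-manifolds $e^{-\rho}$ is the $L^2$-Alexander torsion.

### Previous results

Hughes and Lück [HL, Theorem 1.1] proved the following. If $G$ is residually finite and satisfies the Farrell–Jones Conjecture, then some representative satisfies
$$
\rho(t)=0\quad(t<T_0),\qquad \rho(t)=\chi(F)\log t\quad(t>T_\infty) \tag{1}
$$
for some $T_0>0$ and $T_\infty<\infty$. From now on $T_0$ and $T_\infty$ denote the optimal constants, called the $T$-values in [HL].

Suppose that $F$ is a surface. Let $\lambda\ge1$ be the stretch factor of $f$, so that $\log\lambda$ is the entropy of its mapping class. Dubois, Friedl and Lück [DFL, Theorem 8.5] proved
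$$
T_0\ge\lambda^{-1},\qquad T_\infty\le\lambda .
$$
(These inequalities are printed in the opposite direction in [HL, Remark 4.6].) Duan [D] extended the bound to real classes in the fibred cone.

For fibred knots, Ben Aribi [BA] calls $T_\infty$ the *monomiality limit*. He bounds it by operator norms of Fox Jacobians and raises the problem of finding its exact value. For the figure-eight knot he records $1<T_\infty\le(3+\sqrt5)/2$. I know of no hyperbolic example in which the value had been determined.

### New results

The complex $C_*(\widetilde{T_f})$ is the cone of $1-B$, where $B$ is the chain map induced by $f$ on
$$
D_*=\mathbb ZG\otimes_{\mathbb Z\pi_1F}C_*(\widetilde F).
$$
We orient the circle so that the matrices $B_n$ of $B$ are supported on $\phi^{-1}(1)$. A homotopy inverse of $f$ induces a chain homotopy inverse $B'$ of $B$, with matrices $B'_n$ supported on $\phi^{-1}(-1)$. Write $\mu_X$ for the Brown measure of a matrix $X$, recalled in §2.

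**Theorem A.** *With no hypothesis on $G$, the function $\rho$ is defined. It has a representative such that, for all $t>0$,*
$$
\begin{aligned}
\rho(t)&=c_0+\sum_n(-1)^n\int\log^+(t|w|)\,d\mu_{B_n}(w)\\
&=c_\infty+\chi(F)\log t+\sum_n(-1)^n\int\log^+(|w|/t)\,d\mu_{B'_n}(w).
\end{aligned}
$$
*The constants $c_0,c_\infty$ are logarithms of Fuglede–Kadison determinants of matrices invertible over $\mathbb ZG$. They vanish if $G$ is sofic or $\operatorname{Wh}(G)=0$, and then (1) holds.*

Residually finite groups are sofic, so this contains the theorem of Hughes and Lück. Its proof is short. The main result of this paper is the next theorem.

**Theorem B.** *Let $S$ be a compact connected oriented surface with $\chi(S)<0$, possibly with boundary. Let $f\colon S\to S$ be any orientation-preserving homeomorphism, and let $\lambda$ be the stretch factor of its mapping class. Then*
$$
T_0=\lambda^{-1/2},\qquad T_\infty=\lambda^{1/2}.
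$$
*More precisely, the representative in (1) satisfies $\rho(t)\le\chi(S)\log^+t$ for all $t>0$. The inequality is strict exactly when $\lambda^{-1/2}<t<\lambda^{1/2}$.*

**Corollary.** *The $L^2$-Alexander torsion of such a bundle determines the entropy of its monodromy. The monomiality limit of a nontrivial fibred knot is the square root of its stretch factor. For the figure-eight knot it is $(1+\sqrt5)/2$.*

The bound $T_\infty\le\sqrt\lambda$ comes from the standard fact that rapid decay bounds spectral radii by $\ell^2$-growth. The reverse bound is harder, because a Brown measure need not reach the edge of the spectrum. We split a finite-index subgroup of $G$ along a class on the boundary of the fibred cone. This splitting yields a subspace of positive von Neumann dimension on which a first-return operator expands exponentially (§§3–4). Section 5 verifies the required geometric hypotheses.

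## 2. Brown measure and the proof of Theorem A

For a countable group $G$, let $\mathcal M(G)=M_d(\mathcal N(G))$ be the $d\times d$ matrices over its von Neumann algebra. They act on $\ell^2(G)^d$ from the left. Let $\operatorname{Tr}$ be the trace with $\operatorname{Tr}1=d$, and put $\|X\|_2^2=\operatorname{Tr}X^*X$. The *support* of $X$ is the set of group elements at which some entry has a nonzero Fourier coefficient.

Let $\Delta(X)=\exp\operatorname{Tr}\log|X|$ be the Fuglede–Kadison determinant, taken to be $0$ if $X$ has a kernel. We use three known facts.

**(F1)** The determinant is multiplicative. It is unchanged on passing to an overgroup, and is raised to the power $[G:G']$ on restricting to a finite-index subgroup $G'$. Along a smooth path of invertible operators, $(\log\Delta(U))'=\operatorname{Re}\operatorname{Tr}(U^{-1}U')$. See [L, §3.2] and [CFM, Theorem 1.10].

**(F2)** (Brown [Br].) There is a unique measure $\mu_X$ of mass $d$ on the spectrum of $X$ such that $\log\Delta(z-X)=\int\log|z-w|\,d\mu_X(w)$ for all $z\in\mathbb C$. We put
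$$
r_{\rm Br}(X)=\max\{|w|:w\in\operatorname{supp}\mu_X\}.
$$
This is at most the spectral radius $r(X)$.

**(F3)** (Haagerup–Schultz [HS, Theorem 8.1].) The spectral distribution of $|X^n|^{1/n}$ converges weakly to the image of $\mu_X$ under $w\mapsto|w|$. Their theorem concerns $\mathrm{II}_1$ factors, and applies here because $\mathcal M(G)$ embeds in the factor $\mathcal M(G*\mathbb Z*\mathbb Z)$.

**Lemma 1.** *If $X$ is supported on $\psi^{-1}(1)$ for a homomorphism $\psi\colon G\to\mathbb Z$, then for $t>0$*
$$
\log\Delta(1-tX)=\int\log^+(t|w|)\,d\mu_X(w).
$$
*In particular $\Delta(1-tX)\ge1$, with equality exactly when $t\,r_{\rm Br}(X)\le1$.*

*Proof.* For $|\zeta|=1$, the map $g\mapsto\zeta^{\psi(g)}g$ induces a trace-preserving $*$-automorphism sending $X$ to $\zeta X$. Hence
$$
\log\Delta(1-tX)=\int\log|1-t\zeta w|\,d\mu_X(w).
$$
Average over $\zeta$ and apply Jensen's formula. ∎

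*Proof of Theorem A.* We use the sum and homotopy formulas for $L^2$-torsion [L, §3.3].

Filter $\operatorname{cone}(1-B)_t$ by the skeleta of $F$. The quotients are the two-term complexes $1-tB_n$. By Lemma 1 they are $L^2$-acyclic and of determinant class. The same therefore holds for the cone, and its torsion is
$$
\sum_n(-1)^n\log\Delta(1-tB_n). \tag{2}
$$

Consider a chain homotopy equivalence over $\mathbb ZG$ whose Whitehead torsion is represented by $U\in GL_k(\mathbb ZG)$. It preserves twisted $L^2$-acyclicity and determinant class, and changes the twisted torsion by $\log\Delta(U_t)$. Define $\partial$ linearly by $\partial g=\phi(g)g$. Twisting does not change the coefficient of the identity, so (F1) gives
$$
t\frac{d}{dt}\log\Delta(U_t)=\operatorname{Tr}\big((U^{-1}\partial U)_t\big)=\operatorname{Tr}(U^{-1}\partial U)\in\mathbb Z .
$$
Thus $\log\Delta(U_t)$ equals $\log\Delta(U)$ plus an integer multiple of $\log t$. Applied to $Y\simeq T_f$, together with (2) and Lemma 1, this proves the first formula.

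Next, $1-B$ is chain homotopic to $(-B)(1-B')$. So the torsion of $\operatorname{cone}(1-B)_t$ is the sum of the torsions of $\operatorname{cone}(1-B')_t$ and $\operatorname{cone}(-B)_t$. The first summand is computed as in (2), with $t^{-1}B'_n$ in place of $tB_n$. The differentials of $D_*$ are unaffected by twisting, and $B_t=tB$. Hence the second summand is $\chi(F)\log t+\log\Delta(U')$, where $U'$ represents the Whitehead torsion of $B$. This proves the second formula.

If $G$ is sofic, then $\Delta(U)\ge1$ and $\Delta(U^{-1})\ge1$ by Elek–Szabó [ES], so $\Delta(U)=1$. The same conclusion is immediate if $\operatorname{Wh}(G)=0$. In either case $c_0=c_\infty=0$, and (1) follows because Brown measures have compact support. ∎

## 3. Expansion in HNN extensions

Let
$$
G=\langle A,u\mid uhu^{-1}=\alpha(h),\ h\in H\rangle
$$
be an HNN extension, where $H\le A$ and $\alpha\colon H\to A$ is injective. Call $g\in G$ *generic* if $H\cap gHg^{-1}=1$. The generic elements form a union of $H$-double cosets that is closed under inversion.

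**Proposition 2.** *Let $X=Cu$ with $C\in\mathcal M(A)$. Suppose that $X^m=V_m+W_m$ for every $m\ge1$, where*

- *$V_m$ is a norm limit of finitely supported matrices whose supports consist of generic elements;*
- *$W_m$ is supported on non-generic elements, and $\|W_m\|\to0$.*

*If $\limsup_m\|X^m\|_2^{1/m}>1$, then $\Delta(1-X)>1$.*

The proof combines Powers' norm estimate [P] with two devices from dynamics: an indefinite Lyapunov form and an inequality of Lasota–Yorke type.

*Proof.* Replacing $A$ by $A*_H(H\times\langle z\rangle)$, with $z$ of infinite order, embeds $G$ in a larger HNN extension over $H$. This changes neither the hypotheses nor the conclusion. So we assume that $A$ contains $H\times\langle z\rangle$.

Put
$$
A_i=u^iAu^{-i},\qquad P=\langle A_i:i\ge0\rangle,\qquad Q=\langle A_i:i<0\rangle .
$$
Then $H=A_{-1}\cap A_0$ and $\langle P,Q\rangle=P*_HQ$. For a subgroup $L$, let $E_L\colon\mathcal M(G)\to\mathcal M(L)$ be the conditional expectation that restricts Fourier coefficients to $L$. Write $E=E_H$.

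**Step 1: two identities.** Let $y\in\mathcal M(Q)$. Then $X^*yX=u^{-1}C^*yCu$ lies in $\mathcal M(Q)$. If $E(y)=0$, then $E_A(y)=0$, since $Q\cap A=H$. It follows that $E_A(C^*yC)=0$, so $E_{A_{-1}}(X^*yX)=0$, and therefore $E(X^*yX)=0$.

Define a positive linear map on $\mathcal M(H)$ by $\mathcal L(v)=E(X^*vX)$. The preceding paragraph gives
$$
\mathcal L^m(v)=E(X^{*m}vX^m). \tag{3}
$$

Similarly, if $y\in\mathcal M(P)$ then $XyX^*\in\mathcal M(P)$. If also $E(y)=0$, then $E_{A_{-1}}(y)=0$, so $E_A(XyX^*)=0$. Iterating, we get
$$
E(X^myX^{*m})=E(X^mE(y)X^{*m})\qquad(y\in\mathcal M(P)). \tag{4}
$$

**Step 2: Powers' estimate.** If $p\in\mathcal M(P)$ is a projection and $y\in\mathcal M(Q)$ satisfies $E(y)=0$, then
$$
\|pyp\|\le2\|y\|\,\|E(p)\|^{1/2}. \tag{5}
$$

To see this, compute on $\ell^2(P*_HQ)^d$. Let $\Pi$ be the projection onto the words whose reduced form begins with a letter of $P\setminus H$. Elements of $Q\setminus H$ move this set of words into its complement, so $\Pi y\Pi=0$. Elements of $P\setminus H$ move the complement into the set, so
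$$
(1-\Pi)p(1-\Pi)=(1-\Pi)E(p)(1-\Pi).
$$
Thus $\|p(1-\Pi)\|^2\le\|E(p)\|$. Now (5) follows from
$$
pyp=p(1-\Pi)yp+p\Pi y(1-\Pi)p .
$$

**Step 3: quasi-compactness.** Let $v\in\mathcal M(H)$. The supports of $V_m$ and $W_m$ lie in disjoint unions of $H$-double cosets. Hence the mixed terms vanish in both $E(X^{*m}vX^m)$ and $E(X^mvX^{*m})$.

If $g$ is generic and $g'\in G$, then at most one $h\in H$ satisfies $ghg'\in H$. Indeed, two solutions $h_1,h_2$ give $gh_1h_2^{-1}g^{-1}\in H$. So if $V$ has finite support consisting of generic elements, then $E(V^*vV)$ and $E(VvV^*)$ depend on only finitely many Fourier coefficients of $v$. When $v\ge0$, each coefficient has absolute value at most $\operatorname{Tr}v$.

Given $\varepsilon>0$, choose $m$ with $\|W_m\|^2\le\varepsilon/2$, and approximate $V_m$ closely by such a $V$. By (3), $\mathcal L^m$ is then within $\varepsilon$ of a finite-rank operator on the Banach space $\mathcal M(H)$. Moreover, for some constant $c$,
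$$
\|E(X^mvX^{*m})\|\le\varepsilon\|v\|+c\operatorname{Tr}v\qquad(0\le v\in\mathcal M(H)). \tag{6}
$$
Taking $\varepsilon<1$ shows that the essential spectral radius of $\mathcal L$ is less than $1$. So $\mathcal L$ has only finitely many spectral values of modulus at least $1$.

**Step 4: a Lyapunov form.** By (3), $d\|\mathcal L^m(1)\|\ge\|X^m\|_2^2$, so $r(\mathcal L)>1$. Choose $\theta\in(1,r(\mathcal L))$ outside the spectrum of $\mathcal L$, and put $b=(\mathcal L-\theta)^{-1}(1)$. Then $b=b^*$ and
$$
\mathcal L(b)=\theta b+1 .
$$

Suppose that $b\le0$. Then $a=-b\ge0$ satisfies $\theta a=1+\mathcal L(a)$. This gives $1\le\theta a$ and $\mathcal L(a)\le\theta a$, so $\mathcal L^m(1)\le\theta^{m+1}a$. Since $\mathcal L$ is positive, this contradicts $r(\mathcal L)>\theta$. Hence the spectral projection $p_+=1_{(0,\infty)}(b)$ is nonzero.

Put $q(\xi)=\langle b\xi,\xi\rangle$. Apply (5) to $y=X^*bX-\mathcal L(b)$. We obtain $\eta>0$ such that, for every projection $p\in\mathcal M(P)$ with $\|E(p)\|\le\eta$,
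$$
q(X\xi)\ge\theta q(\xi)+\tfrac12\|\xi\|^2\qquad(\xi\in\operatorname{ran}p). \tag{7}
$$

**Step 5: an expanding subspace.** Put $\beta=2\|b\|$. Fix $m$ and $c$ as in (6), for $\varepsilon=1/(2\beta)$. Choose $\delta\in(0,1)$ so small that
$$
\delta\le\eta,\qquad \beta cd\delta\le\eta/2,\qquad \beta\|X\|^{2n}\delta\le\eta\quad(1\le n<m).
$$
Let $\pi\in\mathcal N(\langle z\rangle)$ be a projection of trace $\delta$. It commutes with $\mathcal M(H)$. So $p_0=\pi p_+$ is a nonzero projection in $\mathcal M(P)$, with $E(p_0)=\delta p_+$. Also $q\ge0$ on $\operatorname{ran}p_0$.

Let $p_n$ be the projection onto the closure of $X^n(\operatorname{ran}p_0)$. It is the support projection of $X^np_0X^{*n}$, so it lies in $\mathcal M(P)$. Its trace is at most $\operatorname{Tr}p_0\le d\delta$.

We prove by induction that $\|E(p_n)\|\le\eta$ for all $n$. This holds for $n=0$. Let $n\ge1$ and assume it for all $j<n$. By (7), $q\ge0$ on the ranges of $p_0,\dots,p_n$. For $j<n$ and $\xi\in\operatorname{ran}p_j$, iterating (7) gives
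$$
\|b\|\,\|X^{n-j}\xi\|^2\ge q(X^{n-j}\xi)\ge\tfrac12\theta^{\,n-j-1}\|\xi\|^2 . \tag{8}
$$
Thus $J=X^{n-j}p_j$ satisfies $\beta J^*J\ge p_j$. By polar decomposition, $\beta JJ^*\ge p_n$. Using (4), we obtain
$$
E(p_n)\le\beta\,E\big(X^{n-j}E(p_j)X^{*(n-j)}\big).
$$
If $n<m$, take $j=0$ to get $\|E(p_n)\|\le\beta\|X\|^{2n}\delta\le\eta$. If $n\ge m$, take $j=n-m$ and use (6) to get
$$
\|E(p_n)\|\le\eta/2+\beta cd\delta\le\eta .
$$
This completes the induction.

**Step 6: conclusion.** Inequality (8), with $j=0$, now holds for every $n\ge1$. So for large $n$ the range of $p_0$ meets the spectral subspace of $|X^n|^{1/n}$ for $[0,\theta^{1/4}]$ only in $0$. That spectral subspace therefore has dimension at most $d-\operatorname{Tr}p_0$.

If $r_{\rm Br}(X)\le1$, then by (F3) its dimension would tend to $d$. Hence $r_{\rm Br}(X)>1$. Apply Lemma 1 to the homomorphism that kills $A$ and sends $u$ to $1$. ∎

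## 4. The Brown radius of a labelled graph

A finitely generated group has *rapid decay* if there are constants $C,s$ such that $\|x\|\le C(1+n)^s\|x\|_2$ for every $x\in\mathbb CG$ supported in the ball of radius $n$. This property passes to finite-index subgroups.

A *labelled graph* over $G$ is a finite strongly connected directed graph, with vertices $1,\dots,d$, in which every edge $e$ carries a sign and a label $g_e\in G$. All paths are directed, and paths of length zero are allowed.

For a path $\gamma$ from $i$ to $j$, let $g_\gamma$ be the product of its labels. Let $[\gamma]$ be the matrix whose only nonzero entry is $\pm g_\gamma$ in position $(i,j)$, the sign being the product of the edge signs. The *matrix* of the graph is $B=\sum_e[e]$, so that
$$
B^n=\sum_{|\gamma|=n}[\gamma].
$$
The graph is *unambiguous* if every path is determined by its endpoints and its label. Its *growth rate* is the Perron–Frobenius eigenvalue of its ordinary adjacency matrix.

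**Theorem 3.** *Let $G$ be finitely presented with rapid decay. Let $B$ be the matrix of an unambiguous labelled graph of growth rate $\lambda>1$, with all edge labels in $\phi^{-1}(1)$ for some homomorphism $\phi\colon G\to\mathbb Z$. Suppose there is an epimorphism $\psi\colon G\to\mathbb Z$ such that:*

*(i) $\psi(g_\gamma)\ge0$ for every closed path $\gamma$;*

*(ii) for every finitely generated $A\le\ker\psi$, some path $\omega$ satisfies $A\cap g_\omega Ag_\omega^{-1}=1$.*

*Then $r_{\rm Br}(B)=r(B)=\sqrt\lambda$.*

*Proof.* By rapid decay and unambiguity, there are constants $C,s$ such that every set $\mathcal P$ of paths of length $n$ satisfies
$$
\Big\|\sum_{\gamma\in\mathcal P}[\gamma]\Big\|\le C(1+n)^s|\mathcal P|^{1/2}. \tag{9}
$$
Hence $r(B)\le\sqrt\lambda$. By Lemma 1, it remains to prove
$$
\Delta(1-tB)>1\quad\text{for all $t>\lambda^{-1/2}$ sufficiently close to $\lambda^{-1/2}$.} \tag{10}
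$$
The homomorphism $\phi$ plays no further role.

**Reduction to $\psi(g_e)\in\{0,1\}$.** Fix $u$ with $\psi(u)=1$. Let $k_i$ be the minimum of $\psi(g_\gamma)$ over paths from $1$ to $i$, which exists by (i). Relabel each edge $e\colon i\to j$ by $u^{k_i}g_eu^{-k_j}$. This conjugates $B$ by a diagonal unitary and makes $\psi(g_e)\ge0$ for every edge.

Choose an integer $N\ge1$ with $N\ge\psi(g_e)$ for all $e$, and restrict to $G'=\psi^{-1}(N\mathbb Z)$. The restricted matrix comes from a covering graph with vertices $(i,a)$, where $0\le a<N$. An edge $e\colon i\to j$ lifts to $(i,a)\to(j,a')$, where $a'\equiv a+\psi(g_e)\pmod N$, with label $u^ag_eu^{-a'}$. On these labels $\psi/N$ takes only the values $0$ and $1$.

Each component of the covering graph is strongly connected and unambiguous, has growth rate $\lambda$, and contains a lift of every path. Both modifications preserve (ii). Indeed, they replace the label $g$ of a path by $u^agu^{-a'}$, with $a,a'$ in a fixed finite set. It suffices to apply (ii) to the group generated by the corresponding conjugates $u^{-a}Au^a$.

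By (F1), it is enough to prove (10) for each component. So we may assume that $\psi(g_e)\in\{0,1\}$ for all $e$, and again fix $u$ with $\psi(u)=1$. Call $e$ a *crossing edge* if $\psi(g_e)=1$.

**The splitting.** By Bieri–Strebel [BS], $G$ is an HNN extension as in §3, with stable letter $u$ and finitely generated base $A\le\ker\psi$. The base can be chosen to contain any prescribed finite subset of $\ker\psi$. Explicitly, take a finite presentation with generators $u,a_1,\dots,a_l$, where the $a_i$ lie in $\ker\psi$ and include that subset. For large $k$, one can take
$$
A=\langle u^ja_iu^{-j}:0\le j\le k\rangle,\qquad H=\langle u^ja_iu^{-j}:0\le j<k\rangle .
$$

We arrange that every edge label lies in $A$ or $Au$, and that $A\ne1$. The latter is possible because $G$ has exponential growth, so $\ker\psi\ne1$. Choose $\omega$ as in (ii). Since $A\neq1$, the path $\omega$ contains a crossing edge.

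We claim that every path $\gamma$ containing $\omega$ has a generic label. As $\gamma'$ runs through the initial segments of $\gamma$, consider the vertices $g_{\gamma'}A$ of the Bass–Serre tree. At each step the vertex either stays fixed or moves across one edge while $\psi$ increases. So these vertices trace a geodesic from $A$ to $g_\gamma A$. The group $A\cap g_\gamma Ag_\gamma^{-1}$ fixes this geodesic pointwise. The subsegment corresponding to $\omega$ has trivial stabiliser, so this group is trivial. Since $H\le A$, the claim follows.

**The first-return operator.** Forbidding a word in a strongly connected graph strictly lowers the growth rate [LM, §4.4]. So for some $\kappa\in[1,\lambda)$, the number of paths of length $n$ avoiding $\omega$ is $O(\kappa^n)$. Fix $t>0$ with
$$
t^2\kappa<1<t^2\lambda .
$$

Write $B=B^{(0)}+B^{(1)}$, where $B^{(1)}$ is the sum over the crossing edges. Paths without crossing edges avoid $\omega$, so $r(tB^{(0)})<1$ by (9). Unambiguity gives $\operatorname{Tr}\big((B^{(0)})^n\big)=0$ for $n\ge1$. The derivative formula in (F1) and the Neumann series then give $\Delta(1-tB^{(0)})=1$. Therefore
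$$
\Delta(1-tB)=\Delta(1-X),\qquad X=(1-tB^{(0)})^{-1}\,tB^{(1)}\in\mathcal M(A)u .
$$

We have $X^m=\sum t^{|\gamma|}[\gamma]$, summed over the paths that have exactly $m$ crossing edges and end with one. For fixed $m$, there are $O((1+n)^m\kappa^n)$ such paths of length $n$. By (9), this sum and all its subsums converge in norm when grouped by length.

Let $V_m$ and $W_m$ be the subsums over generic and non-generic labels, respectively. Paths contributing to $W_m$ avoid $\omega$ and have length at least $m$. Hence, with $C'$ independent of $m$,
$$
\|W_m\|\le C'\sum_{n\ge m}(1+n)^s(t\sqrt\kappa)^n\longrightarrow0 .
$$

Finally, choose $\sigma<1$ with $\sigma t^2\lambda>1$. By unambiguity,
$$
\sum_{m\ge1}\sigma^m\|X^m\|_2^2\ \ge\sum_{\gamma\text{ ending with a crossing edge}}(\sigma t^2)^{|\gamma|}=\infty .
$$
So $\limsup_m\|X^m\|_2^{1/m}>1$. Proposition 2 now gives (10). ∎

## 5. Surface bundles

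Let $f\colon S\to S$ be pseudo-Anosov, with stretch factor $\lambda$. By Thurston's hyperbolisation theorem, the interior of its mapping torus $M$ is hyperbolic of finite volume. So $G=\pi_1M$ is a torsion-free lattice in $PSL_2(\mathbb C)$. We use the following known results.

**(G1)** $G$ has rapid decay. This holds for every lattice in a rank-one Lie group [CR].

**(G2)** $M$ has a finite cover with first Betti number at least $2$. This follows from [A] in the closed case and from [CLR] otherwise.

**(G3)** The classes in $H^1(M;\mathbb R)$ that are nonnegative on all closed orbits of the suspension flow form the closed cone $\mathcal C$ over a fibred face of the Thurston norm ball. This is due to Fried [FLP, Exposé 14]; for manifolds with boundary see [LMT, Theorem 3.13]. The cone is rational polyhedral, contains no line, and has no fibred class on its boundary [T].

**(G4)** A finitely generated subgroup of $G$ is either geometrically finite or the fibre group of a fibration of a finite cover of $M$. This follows from tameness (Agol, Calegari–Gabai) and Canary's covering theorem; see [AFW, §4.1].

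### The graph of a Markov partition

**Lemma 4.** *There is a cellular model for $f$, of dimension at most $2$, with the following properties.*

1. *$r(B_0)\le1$ and $r(B_2)\le1$.*
2. *$B_1$ is the matrix of an unambiguous labelled graph of growth rate $\lambda$.*
3. *Up to conjugacy and positive powers, the labels of the nontrivial closed paths are the closed orbits of the suspension flow.*

*Proof.* Collapse the boundary components of $S$ to marked points, obtaining a closed surface $\bar S$. Let $\Sigma$ be the set of marked and singular points.

We use the standard Markov partition [FLP, Exposés 9–10]. Take short stable prongs of equal length at the points of $\Sigma$. Prolong the unstable prongs until they hit these, and then prolong the stable prongs until they hit the unstable ones. The resulting unions of stars $\partial^s$ and $\partial^u$ cut $\bar S$ into rectangles, and
$$
f(\partial^s)\subset\partial^s,\qquad f(\partial^u)\supset\partial^u .
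$$

Collapsing the stable segments of $\bar S\setminus\partial^u$ is a homotopy equivalence onto a graph $\Gamma$, whose edges correspond to the rectangles. The map $f$ induces a cellular map of $\Gamma$. Up to homotopy, $S$ is obtained from $\Gamma$ by attaching one disc for each unmarked point of $\Sigma$, and $f$ permutes these discs.

In this model, each row of $B_0^n$ or $B_2^n$ has a single nonzero entry, of the form $\pm g$. These powers are therefore uniformly bounded, which proves (1).

The matrix $B_1$ is the matrix of the labelled transition graph. That graph has an edge $i\to j$ for each passage of the image of the $i$-th rectangle through the $j$-th. It is strongly connected and has growth rate $\lambda$.

Choose an unstable segment $I$ across a lift of the $i$-th rectangle to $\widetilde S$. The paths of length $n$ from $i$ correspond to the successive passages of $\tilde f^n(I)$ through lifted rectangles. The label of a path determines $n$, through $\phi$. The label and the terminal vertex together determine the lifted rectangle. An unstable segment in $\widetilde S$ cannot cross the same lifted rectangle twice. Otherwise it would meet a stable segment twice, producing a bigon, which the Euler–Poincaré formula forbids. This proves (2).

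Statement (3) is the usual coding of periodic orbits by closed paths. A closed path that codes a marked point corresponds to the orbit on $\partial M$ of an adjacent prong. ∎

### A class on the boundary of the fibred cone

**Lemma 5.** *If $b_1(M)\ge2$, then the graph of Lemma 4 satisfies (i) and (ii) of Theorem 3.*

*Proof.* Choose a primitive integral class $\psi\in\partial\mathcal C$. Condition (i) follows from (G3) and Lemma 4(3). Since $-\psi\notin\mathcal C$, some closed path $c$ has $\psi(g_c)>0$.

We first find a closed path $\gamma$ whose label $g$ is loxodromic and satisfies $\psi(g)>0$. As $\lambda>1$, there are distinct closed paths $a,b$ of equal length at the base vertex of $c$. Put $x=g_{ca}$ and $x'=g_{cb}$. Both have positive $\psi$-value, and by unambiguity they do not commute. If either is loxodromic, use it. Otherwise they are parabolics with distinct fixed points, and $x^kx'$ is loxodromic for large $k$.

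Now let $A\le\ker\psi$ be finitely generated. Suppose that $A$ were the fibre group of a finite cover. Then it would have finite index in $\ker\psi$, so $\ker\psi$ would be finitely generated. By Stallings' fibration theorem $\psi$ would be fibred, contrary to (G3). Hence $A$ is geometrically finite by (G4).

Neither fixed point of $g$ lies in the limit set $\Lambda(A)$. Indeed, every point of $\Lambda(A)$ is conical or parabolic [BM]. In a discrete group, a loxodromic fixed point is never parabolic. If a fixed point of $g$ were conical for $A$, there would be $a_k\in A$ and integers $n_k$, with $|n_k|\to\infty$, such that all $g^{-n_k}a_k$ lie in a finite set. Then $A$ would contain a nonzero power of $g$, which is impossible since $\psi(g)>0$.

It follows that $g^n\Lambda(A)\cap\Lambda(A)=\emptyset$ for large $n$. A nontrivial element of $A\cap g^nAg^{-n}$ would have a fixed point in both limit sets. So this intersection is trivial, and $\omega=\gamma^n$ satisfies (ii). ∎

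### Proof of Theorem B

The fundamental groups of these surface bundles are residually finite, so Theorem A applies with $c_0=c_\infty=0$. Write $\rho_f$ for the representative that vanishes near $0$. We first prove
$$
\rho_f(t)=0\quad(0<t\le\lambda^{-1/2}),\qquad \rho_f(t)<0\quad(\lambda^{-1/2}<t\le1). \tag{11}
$$
We use the covering, scaling, sum and product formulas listed in [HL, §2.7].

A connected cover of $T_f$ of finite degree $D$ is the mapping torus of a lift $f'$ of some power $f^k$, with $k\ge1$. Its stretch factor is $\lambda^k$, and
$$
\rho_{f'}(t^k)=D\,\rho_f(t).
$$
So (11) holds for $f$ if and only if it holds for $f'$.

Suppose that $f$ is pseudo-Anosov. By (G2) we may assume that $b_1(M)\ge2$. For $t\le1$, Theorem A and Lemma 4(1) give
$$
\rho_f(t)=-\int\log^+(t|w|)\,d\mu_{B_1}(w).
$$
By (G1) and Lemmas 4 and 5, Theorem 3 applies and gives $r_{\rm Br}(B_1)=\sqrt\lambda$. This proves (11) in the pseudo-Anosov case.

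For general $f$, apply the Nielsen–Thurston classification. After passing to a power, $T_f$ splits along incompressible tori into products $S'\times S^1$ and mapping tori of pseudo-Anosov maps $f_j$. The number $\lambda$ is the largest stretch factor of the $f_j$, or $1$ if there are none. The tori contribute $0$ to the torsion, and each product contributes $\chi(S')\log^+t$. Hence
$$
\rho_f(t)=\sum_j\rho_{f_j}(t)\qquad(t\le1).
$$
Every summand is nonpositive, so (11) follows from the pseudo-Anosov case.

Finally, the second formula of Theorem A says that
$$
\rho_f(t)=\chi(S)\log t+\rho_{f^{-1}}(1/t).
$$
The maps $f$ and $f^{-1}$ have the same stretch factor. Applying (11) to $f^{-1}$ therefore proves the assertion for $t\ge1$.

If $\lambda>1$, this gives the stated values of $T_0$ and $T_\infty$. If $\lambda=1$, then $\rho_f(t)=\chi(S)\log^+t$ with $\chi(S)\ne0$, so $T_0=T_\infty=1$. ∎

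*Proof of the Corollary.* The entropy is $\log\lambda=2\log T_\infty$. The $L^2$-Alexander invariant of a knot is $\max(1,t)\,e^{-\rho(t)}$ up to a power of $t$ [DFL], so its monomiality limit is $T_\infty$. For the figure-eight knot,
$$
\lambda=\frac{3+\sqrt5}{2}=\Big(\frac{1+\sqrt5}{2}\Big)^2. \qquad ∎
$$
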